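\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[most]{tcolorbox}
\usepackage[hidelinks]{hyperref}

\newtcolorbox[auto counter,number within=section]{problem}[1]{%
  colback=white,colframe=black,boxrule=0.5pt,arc=0pt,
  fonttitle=\bfseries,title={Problem~\thetcbcounter: #1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}{Proposition}
\newenvironment{subproof}
  {\begin{proof}\renewcommand{\qedsymbol}{$\triangle$}}{\end{proof}}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\CC}{\textnormal{\textsc{Clique-Coloring}}}
\newcommand{\Coll}{\textnormal{\textsc{Collision}}}
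\newcommand{\CE}{\textnormal{\textsc{Common-Edge}}}

\title{Complexity of Dag-Like Protocols with Equality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dag-like communication protocol solves a search problem by following sets of
input pairs down an acyclic graph. Exponential lower bounds are known when the
sets are rectangles or are defined by one inequality $f(x)<g(y)$. These cases
correspond to monotone Boolean circuits and monotone real circuits. For sets
defined by an \emph{equality} $f(x)=g(y)$, it has been an open problem to prove
a superpolynomial lower bound. We solve this problem and obtain the following
results.
\begin{itemize}
\item Protocols with equality need size $2^{n^{\Omega(1)}}$ for the
clique--coloring game on $n$ vertices and for finding a collision among $n$
pigeons. The bound holds for all protocols whose sets have short randomized
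sketches.
\item A bound of the same form holds for intersections of $n^{\Omega(1)}$
inequalities, and for Kraj\'{\i}\v{c}ek's protocols with $n^{\Omega(1)}$ rounds
of real communication per node.
\item The clique--coloring and bit pigeonhole formulas need refutations of
length $2^{n^{\Omega(1)}}$ in dag-like resolution over cutting planes of width
$n^{\Omega(1)}$, with no restriction on the coefficients. Lines may also contain
systems of linear equations over arbitrary rings.
\end{itemize}
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}
\label{sec:intro}

In a two-party search problem, Alice holds $x$, Bob holds $y$, and they look for
an answer that is valid for the pair. A \emph{dag-like protocol} attaches a set
of input pairs to each node of an acyclic graph. The root carries all pairs, the
set at a node is covered by the sets at its children, and one answer is valid
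throughout the set at a sink. The power of the model depends on which sets are
allowed. Rectangles correspond to monotone Boolean circuits \cite{Raz95,Sok17}.
\emph{Triangles}, the sets defined by an inequality $f(x)<g(y)$, correspond to
monotone real circuits \cite{HP18}. Both models have exponential lower bounds
\cite{Raz85,AB87,Pud97,HC99}, which give lower bounds for resolution and cutting
planes \cite{Kra97,Pud97}. Our subject is \emph{protocols with equality}, whose
sets are defined by $f(x)=g(y)$ for arbitrary functions $f$ and $g$.

Two examples show how this model arises. In resolution over parities
\cite{IS20}, the assignments that falsify a line form an affine subspace. When
the variables are divided between the players, membership in this subspace is a
single equality. In resolution over cutting planes, R(CP) \cite{Kra98b}, a line
of width $w$ is a disjunction of $w$ linear inequalities, and its falsifying set
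is an intersection of $w$ triangles. Garg, G\"o\"os, Kamath and Sokolov
\cite{GGKS20} proposed both kinds of sets as targets for new lower bounds.
Folwarczn\'y \cite{Fol22} showed that the two resulting models are polynomially
equivalent for every constant $w\ge2$, and named a superpolynomial lower bound
for protocols with equality as the main open problem.

The difficulty is that an equality set may consist of a huge number of tiny
rectangles. There are too many for a union bound. They cannot be removed by
discarding a few inputs either, since together they may meet every row and every
column. Hashing replaces them by fewer rectangles, but it introduces errors, and
the erroneous pairs may fill the very rectangles that a lower bound argument
reaches.

We prove an exponential lower bound for protocols with equality. It applies to
two problems in which Bob colors $n\approx c^2$ vertices with $c$ colors. In
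\CC{}, Alice holds a clique on $c+1$ vertices, and the players look for a
monochromatic edge of it. In \Coll{}, she holds a second coloring, and they look
for two vertices on which both colorings agree. For both problems we show that
more than $2^{\lfloor c^{1/150}\rfloor}$ nodes are needed. We have not tried to
optimize the exponent.

The only property of equality that we use is that it has short randomized
\emph{sketches}: each player sends a few bits to a referee, who then decides with
small error. Our main theorem covers every protocol whose sets have this
property. Its proof constructs an adversary who walks down the graph for
exponentially many steps while avoiding the errors of the sketches.

We then turn to the protocols of Kraj\'{\i}\v{c}ek \cite{Kra98a}, in which each
node is evaluated by several adaptive comparisons of real numbers. We obtain a
lower bound of $2^{c^{1/160}}$ with up to $c^{1/160}$ comparisons. This gives the
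same bound for semantic refutations whose lines are arbitrary Boolean
combinations of that many linear inequalities and linear systems. In particular,
it applies to dag-like R(CP) of small polynomial width with arbitrary
coefficients.

After discussing earlier work, we fix the model in Section~\ref{sec:prelims}.
Section~\ref{sec:eq} states the main theorem and outlines its proof.
Sections~\ref{sec:real} and~\ref{sec:proofs} treat real communication and proof
systems, and Section~\ref{sec:disc} lists some questions. The proofs are
collected in the appendix.

\subsection{Related Literature}

The closest earlier work is \cite{Fol22}, which compares the models above but
proves no lower bound for them. Our Lemma~\ref{lem:sim} adapts its simulation.
The lifting theorems of \cite{GGKS20} apply to rectangles and to single
triangles. For the bit pigeonhole principle, lower bounds in cutting planes were
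proved by Hrube\v{s} and Pudl\'ak \cite{HP17} and improved by Beame and Whitmeyer
\cite{BW25}.

Kraj\'{\i}\v{c}ek \cite{Kra98a} proved a lower bound for the tree-like case of
his protocols. His lower bound for dag-like R(CP) \cite{Kra98b} restricts both
the width and the coefficients, while the bound of Gl\"aser and Pfetsch
\cite{GP24} concerns tree-like proofs. In \cite{Kra18}, lower bounds for narrow
R(CP) and for resolution over parities are reduced to lower bounds for protocols
that make errors. The latter are left open there, and partial results appear in
\cite{KO18}.

Some algebraic systems have recently been treated directly. Following lower
bounds for regular and bounded-depth resolution over parities \cite{EGI24,AI25},
Braun \cite{Bra26} proved a bound of $2^{\Omega(n/\log^2 n)}$ for the bit
pigeonhole principle in the unrestricted system, and Pang \cite{Pan26} proved a
degree--size relation for resolution over polynomials. For resolution over
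parities, Braun's bound is much larger than ours. Our theorem differs in that it
assumes no algebraic structure in $f$ and $g$. Sheshadri \cite{She26} proved
exponential lower bounds for clique--coloring formulas in several systems,
including one whose lines are disjunctions of few systems of linear equations
over a prime field. The falsifying set of such a line is an intersection of
\emph{complements} of equality sets. Lines of this form are among those
considered in Section~\ref{sec:proofs}.

Our proof borrows several ideas. Exponentially distributed thresholds are used
as in the graph decompositions of Miller, Peng and Xu \cite{MPX13}, a method that
goes back to Linial and Saks \cite{LS93}. Lemma~\ref{lem:classes} is a version of
the density-restoring partition of G\"o\"os, Pitassi and Watson \cite{GPW17}. The
invariant that a set of inputs cannot be covered by few answers comes from
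bottleneck counting \cite{HC99,Sok24,BW25}. Dividing a long walk at its midpoint
is familiar from Savitch's theorem \cite{Sav70}.

\section{Preliminaries}
\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$ and take logarithms to base two. In the context of
graphs, a \emph{pair} is a two-element subset of $[n]$, and a graph is identified
with its set of edges. For a coloring $y\in[c]^n$, let
\[
B(y)=\bigl\{\{i,j\}\colon i\ne j,\ y_i=y_j\bigr\}.
\]
A search problem specifies finite input sets $\cX$ and $\cY$, and a set of valid
answers for each $(x,y)\in\cX\times\cY$.

\begin{definition}
\textnormal{(\cite{GGKS20,Fol22}).}
A \emph{protocol} for a search problem is a directed acyclic graph with a
designated root and a set $T_v\subseteq\cX\times\cY$ for each node $v$, such that:
\begin{itemize}
\item the set at the root is $\cX\times\cY$;
\item if $v$ is not a sink, then $T_v$ is contained in the union of the sets at
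its children;
\item each sink $v$ is labeled by an answer that is valid for all $(x,y)\in T_v$.
\end{itemize}
Its \emph{size} is the number of nodes, and its \emph{degree} is the maximum
out-degree.
\end{definition}

\begin{definition}
An \emph{equality set} is a set $\{(x,y)\colon f(x)=g(y)\}$, where $f$ and $g$ are
arbitrary functions. A \emph{protocol with equality} is a protocol in which every
$T_v$ is an equality set.
\end{definition}

Equality sets are also called block-diagonal. Every rectangle is an equality set,
and so is every intersection of equality sets.

\section{Protocols with Equality and with Short Sketches}
\label{sec:eq}

We begin by defining the two hard problems. The first is the monotone
Karchmer--Wigderson game of the clique function, restricted to cliques and
complete multipartite graphs. The second is the search problem of the bit
pigeonhole principle when each player holds half of every pigeon's address.

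\begin{problem}{\CC{}}
\textbf{Parameter:} An integer $c\ge2$, with $n=c^2+c$.\\
\textbf{Input:} Alice has $x\subseteq[n]$ with $|x|=c+1$. Bob has $y\in[c]^n$.\\
\textbf{Task:} Find a pair $\{i,j\}\subseteq x$ with $y_i=y_j$.
\end{problem}

\begin{problem}{\Coll{}}
\textbf{Parameter:} An integer $c\ge2$, with $n=c^2+1$.\\
\textbf{Input:} Alice has $x\in[c]^n$. Bob has $y\in[c]^n$.\\
\textbf{Task:} Find a pair $\{i,j\}$ with $x_i=x_j$ and $y_i=y_j$.
\end{problem}

\begin{theorem}
\label{thm:eq}
Let $c$ be sufficiently large and let $h=\lfloor c^{1/150}\rfloor$. Every
protocol with equality of degree at most $h$ for \CC{} or for \Coll{} has size
greater than $2^h$.
\end{theorem}

Some bound on the degree is necessary, since otherwise the root could have one
child for each answer. We derive Theorem~\ref{thm:eq} from a statement that is
more general in both the sets and the problem.

\begin{definition}
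A set $T\subseteq\cX\times\cY$ has \emph{sketching cost} at most $r$ if there is
a distribution on triples of functions $\alpha\colon\cX\to\{0,1\}^r$,
$\beta\colon\cY\to\{0,1\}^r$ and $\psi\colon\{0,1\}^{2r}\to\{0,1\}$ such that
$\Prob[\psi(\alpha(x),\beta(y))=\mathbf{1}_T(x,y)]\ge2/3$ for every $(x,y)$.
\end{definition}

This is simultaneous communication with public coins. Equality sets have
sketching cost at most two. There are also sets of logarithmic sketching cost
that need linearly many equality queries \cite{CLV19}.

\begin{definition}
A \emph{$c$-spread family} on $[n]$ consists of a finite set $\cX$, a probability
distribution $\mu$ on $\cX$ with full support, and a graph $A(x)$ on $[n]$ for
each $x\in\cX$, such that $\mu\{x\colon F\subseteq A(x)\}\le c^{-|F|}$ for every
forest $F$.
\end{definition}

\begin{problem}{\CE{}}
\textbf{Parameter:} A $c$-spread family $(\cX,\mu,A)$ on $[n]$.\\
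\textbf{Input:} Alice has $x\in\cX$. Bob has $y\in\cY=[c]^n$.\\
\textbf{Task:} Find a pair in $A(x)\cap B(y)$.
\end{problem}

\begin{theorem}
\label{thm:main}
Let $c$ be sufficiently large, let $h=\lfloor c^{1/150}\rfloor$, and let
$2\le n\le2^h$. Consider \CE{} for any $c$-spread family on $[n]$. Every protocol
for it of degree at most $h$, in which all sets have sketching cost at most $h$,
has size greater than $2^h$.
\end{theorem}

We outline the proof. The adversary fixes a typical $y$ and walks down the graph.
She holds a large set of Alice's inputs, called a \emph{cell}, in which no pair
of $B(y)$ is common. She cannot be at a sink, so she can always move to a child.
Each move shrinks the cell, and she must therefore keep rebuilding it from short
sketches of $y$. The danger is that every move makes $x$ slightly more dependent
on $y$. After many moves the cell could consist only of errors of the sketches.

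We measure this dependence separately for each node $i$. Let $X_i(x)$ be Alice's
sketch for $i$. The \emph{exposure} of $i$ is the logarithm of the factor by
which the adversary's choices inflate the probability of the value $X_i(x)$.
While the exposure is small, the errors at $i$ remain rare. The adversary's
choices depend on the exposures in turn, and we resolve this circularity with
Brouwer's fixed-point theorem.

Every node receives an independent random threshold. When its exposure passes the
threshold, the adversary \emph{pins} the node, which means that she keeps
$X_i(x)$ fixed. The thresholds are distributed so that, if no exposure is far
above its threshold, then only $\mathrm{poly}(h)$ exposures are above their
thresholds at all. Hence pinning leaves the cell large.

To make $2^\ell$ moves, the adversary makes $2^{\ell-1}$ moves recursively,
rebuilds the cell, pins the nodes that have passed their thresholds, makes another
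$2^{\ell-1}$ moves, and releases the new pins. A node pinned at the midpoint gains
almost nothing in the second half. Every other node that was free at the start
begins the second half below its threshold. Doubling the length of the walk thus
increases the excess over the thresholds only \emph{additively}. This allows a
walk of length $2^h$, which is impossible in an acyclic graph with at most $2^h$
nodes.

\section{Protocols with Real Communication}
\label{sec:real}

We next consider nodes that are evaluated by several comparisons. A
\emph{comparison tree} is a decision tree on $\cX\times\cY$ in which each query
returns the sign of $f(x)-g(y)$, in $\{-,0,+\}$. Each query has its own
real-valued functions $f$ and $g$. The following definition is that of
\cite{Kra98a}, with ties reported as a separate outcome.

\begin{definition}
A protocol, of any degree, has \emph{real cost} at most $w$ if:
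\begin{itemize}
\item for every node $v$, a comparison tree of depth at most $w$ decides
membership in $T_v$;
\item for every non-sink $v$, a comparison tree of depth at most $w$ outputs a
child $v'$ of $v$, with $(x,y)\in T_{v'}$ whenever $(x,y)\in T_v$.
\end{itemize}
\end{definition}

In degree two the first condition implies the second, because it suffices to test
one child. In particular, a protocol of degree two whose sets are intersections
of $w$ triangles has real cost at most $w$. Folwarczn\'y \cite{Fol22} simulates
such protocols by comparing numbers bit by bit, and his argument extends to
adaptive comparisons.

\begin{lemma}
\label{lem:sim}
Let $p$ be a positive integer with $|\cX|+|\cY|\le2^p$. A protocol of size $L$
and real cost at most $w$ can be converted into a protocol with equality for the
same problem, of degree at most three and size at most $L(3p+1)^{3w}$.
\end{lemma}

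\begin{theorem}
\label{thm:real}
For sufficiently large $c$, every protocol of real cost at most $c^{1/160}$ for
\CC{} or for \Coll{} has size at least $2^{c^{1/160}}$.
\end{theorem}

\section{Refutations with Few Linear Tests per Line}
\label{sec:proofs}

We now apply Theorem~\ref{thm:real} to propositional proofs. A \emph{linear test}
on Boolean variables $z_1,z_2,\dots$ is either an inequality
$\sum_j a_jz_j\ge a_0$ with real coefficients, or an equation $\sum_j a_jz_j=a_0$
with coefficients in an abelian group. The group may vary from test to test. A
whole system of linear equations over a ring is therefore a single test.

\begin{definition}
A \emph{$w$-line} is a Boolean function computed by a decision tree of depth at
most $w$ whose queries are linear tests. A \emph{semantic $w$-refutation} of a CNF
formula is a sequence of $w$-lines that ends with the constant $0$, in which every
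line is a clause of the formula or is implied by at most two earlier lines. Its
\emph{length} is the number of lines.
\end{definition}

Lines of semantic cutting planes and of resolution over parities are $1$-lines.
Lines of width $w$ in R(CP), and in resolution over linear equations \cite{RT08},
are $w$-lines whatever their coefficients.

The \emph{clique--coloring formula} has $n=c^2+c$ vertices and variables $e_{ij}$,
$\kappa_{a,i}$ and $\chi_{i,d}$, for pairs $\{i,j\}$, vertices $i$, indices
$a\in[c+1]$ and colors $d\in[c]$. One group of clauses says that $\kappa$ lists a
clique of $c+1$ distinct vertices in the graph $e$. A second group says that
$\chi$ gives each vertex a color. The remaining clauses are
$\neg e_{ij}\lor\neg\chi_{i,d}\lor\neg\chi_{j,d}$. For $c$ a power of two, the
\emph{bit pigeonhole formula} gives each of $n=c^2+1$ pigeons an address of
$2\log c$ bits. For every two pigeons and every address, it has a clause saying
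that they do not both have that address.

\begin{theorem}
\label{thm:proofs}
Let $c$ be sufficiently large and let $1\le w\le c^{1/160}$. Every semantic
$w$-refutation of the clique--coloring formula or of the bit pigeonhole formula
has length at least $2^{c^{1/160}}$.
\end{theorem}

\section{Discussion}
\label{sec:disc}

Several questions remain. Our argument uses the fact that each player's sketch
depends only on that player's input. We do not know whether
Theorem~\ref{thm:main} holds for all sets of small two-way randomized
communication complexity, or for the protocols with arbitrary errors of
\cite{Kra18}.

We also use the fact that a given pair rarely lies in $B(y)$. This has no direct
analogue for the index gadget, so we do not obtain a lifting theorem in the style
of \cite{GGKS20}. It would be interesting to know which gadgets lift resolution
width to the size of protocols with equality.

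Finally, our exponents are much smaller than those known for single triangles, and
we expect that they can be improved. The restriction on $w$ cannot be removed
from Theorem~\ref{thm:real}: with $\binom n2$ comparisons, the root can test every
possible answer. Lower bounds for R(CP) of unrestricted width therefore need a
different argument.

\newpage
\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

Appendices~\ref{app:eq}, \ref{app:real} and~\ref{app:proofs} prove the results of
Sections~\ref{sec:eq}, \ref{sec:real} and~\ref{sec:proofs}, respectively. A proof
inside another proof ends with $\triangle$. Besides standard probability
inequalities, we use Brouwer's theorem: every continuous map from a nonempty
compact convex subset of a Euclidean space to itself has a fixed point.

For a set $F$ of pairs, let $\spn F$ be the set of pairs whose two vertices are
joined by a path in $F$. We have $|\spn F|\le|F|^2$, and every forest contained in
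$\spn F$ has at most $|F|$ edges. Moreover, $F\subseteq B(y)$ implies
$\spn F\subseteq B(y)$.

\appendix
\section{Proofs of Section \ref{sec:eq} (Equality and Sketches)}
\label{app:eq}

We first deduce the bound for equality from the general theorem.

\begin{proof}
(\textbf{Theorem~\ref{thm:eq}}).
To sketch $f(x)=g(y)$, both players apply the same uniformly random function with
range $\{0,1\}^2$, and the referee compares the results. The error is at most
$1/4$.

It remains to express the two problems as instances of \CE{}. Take $\mu$ to be
uniform. For \Coll{}, let $A(x)=B(x)$. A forest $F$ is contained in $A(x)$ with
probability exactly $c^{-|F|}$. For \CC{}, let $A(x)$ be the complete graph on
$x$. A forest $F$ covers at least $|F|$ vertices, so it is contained in $A(x)$ with
probability at most $((c+1)/n)^{|F|}=c^{-|F|}$. Hence Theorem~\ref{thm:main}
applies.
\end{proof}

The rest of this section proves Theorem~\ref{thm:main}. Suppose, for a
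contradiction, that there is a protocol as in the theorem whose node set $V$
satisfies $|V|\le2^h$. Let $\nu$ be the uniform distribution on $\cY$.

\paragraph{Parameters.}
We define the following quantities in order. Each is explained where it is first
used.
\begin{gather*}
t=h^2,\qquad N_0=2^{3h^4},\qquad \Delta=7h^4,\qquad W=(h+1)\Delta,\qquad D=2hW,\\
m=D+W+4h^4,\qquad s=18hm,\qquad \varepsilon=2^{-s-3h^2},\qquad
N=N_0\varepsilon^{-2h},\\
K=h+\log N,\qquad m'=hK+4h^4,\qquad s'=s+18hm',\qquad b=K(s'+h+2),\\
k=\bigl(2h\log(1/\varepsilon)+t\bigr)^2,\qquad \gamma=\frac1{2hk},\qquad
M=(3b/\gamma)^2.
\end{gather*}
We have $m'\ge m$, and
\[
s=O(h^7),\quad K=O(h^8),\quad s'=O(h^{10}),\quad b=O(h^{18}),\quad
1/\gamma=O(h^{17}),\quad M=O(h^{70}).
\]
Since $c\ge h^{150}$, for sufficiently large $c$ it follows that
\begin{equation}
\label{eq:c}
c\ge4/\gamma\qquad\text{and}\qquad\sqrt c\ge8htM.
\end{equation}

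\paragraph{Sketches.}
By Hoeffding's inequality, the majority of $18j$ independent runs of a sketch errs
with probability at most $e^{-j}\le2^{-j}$. For every node $v$, apply this with
$j=m$ and with $j=m'$, and fix the coins by averaging. We obtain a \emph{short}
and a \emph{long} deterministic sketch. They accept sets $T'_v$ and $T''_v$, which
differ from $T_v$ on sets of $(\mu\times\nu)$-measure at most $2^{-m}$ and
$2^{-m'}$, respectively.

Let $Y_v(y)\in\{0,1\}^s$ be Bob's message in the short sketch. Let
$X_v(x)\in\{0,1\}^{s'}$ consist of Alice's messages in both sketches. Let $E_v$ be
the symmetric difference of $T'_v$ and $T''_v$, and let $E_*$ be the union, over
all $v$, of the symmetric differences of $T''_v$ and $T_v$. Then
\begin{equation}
\label{eq:errors}
(\mu\times\nu)(E_v)\le2^{1-m},\qquad(\mu\times\nu)(E_*)\le2^{h-m'}.
\end{equation}
Membership in $T'_v$ depends only on $x$ and $Y_v(y)$. Membership in $E_v$ depends
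only on $X_v(x)$ and $y$. Outside $E_v\cup E_*$, the sets $T'_v$ and $T_v$ agree.

\paragraph{Heavy pairs.}
Call a pair $u$ \emph{heavy} for a nonempty set $C\subseteq\cX$ if
$\mu(u\in A(x)\mid x\in C)\ge\gamma$.

\begin{lemma}
\label{lem:heavy}
If $\mu(C)\ge2^{-b}$, then at most $M$ pairs are heavy for $C$.
\end{lemma}

\begin{proof}
Let $\rho=3b/\gamma$, which is an integer. Suppose that the heavy pairs contain a
forest $F$ with $\rho$ edges. Jensen's inequality, applied inside $C$, gives
\[
\EX_{x\sim\mu}\,2^{|F\cap A(x)|}\ge\mu(C)\,2^{\gamma\rho}\ge2^{2b}.
\]
On the other hand, spreadness and \eqref{eq:c} give
\[
\EX_{x\sim\mu}\,2^{|F\cap A(x)|}
=\sum_{F'\subseteq F}\mu\{x\colon F'\subseteq A(x)\}
\le(1+1/c)^\rho\le2^{2\rho/c}\le2^{3b/2},
\]
a contradiction. So a maximal forest $F$ of heavy pairs has fewer than $\rho$
edges. All heavy pairs lie in $\spn F$, which has size at most $\rho^2=M$.
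\end{proof}

\paragraph{Bob's classes.}
An \emph{address} is a sequence $\tau=((\ell_1,v_1),\dots,(\ell_j,v_j))$, possibly
empty, of integers $h\ge\ell_1>\dots>\ell_j\ge1$ and nodes $v_1,\dots,v_j$. We
call the integers \emph{scales}. An address will record the midpoints of the
recursive calls that are in progress. There are $(|V|+1)^h\le2^{2h^2}$ addresses.
For any nonempty sequence $\tau$, we write $\tau^-$ for $\tau$ without its last
entry.

For each address, we group Bob's inputs by their short sketches. We refine the
groups so that, apart from a small known forest, monochromatic pairs remain
unlikely.

\begin{lemma}
\label{lem:classes}
For every address $\tau$ there is a family $\cP_\tau$ of disjoint nonempty subsets
of $\cY$, called \emph{classes}, with a forest $F_\Gamma$ for each
$\Gamma\in\cP_\tau$, such that the following hold.
\begin{enumerate}
\item We have $\cP_\emptyset=\{\cY\}$. If $\tau$ ends with $(\ell,v)$, then each
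class of $\tau$ lies in a class of $\tau^-$, and $Y_v$ is constant on it.
\item We have $F_\Gamma\subseteq B(y)$ for all $y\in\Gamma$. If $F$ is disjoint
from $F_\Gamma$ and $F\cup F_\Gamma$ is a forest, then
$\nu(F\subseteq B(y)\mid y\in\Gamma)\le c^{-|F|/2}$.
\item We have $|F_\Gamma|\le2h\log(1/\varepsilon)$ and
$|\cP_\tau|\le\varepsilon^{-2h}$.
\item With probability at least $1-2^{-h^2}$, a random $y\sim\nu$ lies in a class
of every address.
\end{enumerate}
\end{lemma}

\begin{proof}
The class of the empty address receives the empty forest. Suppose that $\tau$ ends
with $(\ell,v)$ and that $\cP_{\tau^-}$ is defined. For each
$\Gamma\in\cP_{\tau^-}$ and each $a\in\{0,1\}^s$, start with
$R=\{y\in\Gamma\colon Y_v(y)=a\}$ and repeat the following step while
$\nu(R)\ge\varepsilon\nu(\Gamma)$. Choose an inclusion-maximal set $F'$, disjoint
from $F_\Gamma$, such that $F_\Gamma\cup F'$ is a forest and
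\[
\nu(F'\subseteq B(y)\mid y\in R)\ge c^{-|F'|/2}.
\]
The empty set satisfies these conditions, so $F'$ exists. Make
$\Gamma'=\{y\in R\colon F'\subseteq B(y)\}$ a class of $\tau$, put
$F_{\Gamma'}=F_\Gamma\cup F'$, and remove $\Gamma'$ from $R$.

Item 1 holds by construction. If a set $F$ violated item 2 for $\Gamma'$, then
$F'\cup F$ would contradict the maximality of $F'$. For item 3, note that
$\nu(\Gamma')\ge\varepsilon c^{-|F'|/2}\nu(\Gamma)$. Addresses have length at most
$h$, so by induction every class $\Gamma$ satisfies
\[
\varepsilon^hc^{-|F_\Gamma|/2}\le\nu(\Gamma)
\le\nu\{y\colon F_\Gamma\subseteq B(y)\}=c^{-|F_\Gamma|}.
\]
Thus $c^{-|F_\Gamma|/2}\ge\varepsilon^h$ and $\nu(\Gamma)\ge\varepsilon^{2h}$, which
gives both bounds. Finally, the inputs that lie in a class of $\tau^-$ but in no
class of $\tau$ have measure at most $2^s\varepsilon=2^{-3h^2}$. Summing over the
addresses gives item 4.
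\end{proof}

\paragraph{Contexts.}
A \emph{context} is a sequence $\sigma$ of \emph{frames}
$(\ell_1,v_1,\Gamma_1,Z_1),\dots,(\ell_j,v_j,\Gamma_j,Z_j)$, possibly empty, such
that:
\begin{itemize}
\item the entries $(\ell_1,v_1),\dots,(\ell_j,v_j)$ form an address;
\item each $\Gamma_r$ is a class of the length-$r$ prefix of this address, and
$\Gamma_1\supseteq\dots\supseteq\Gamma_j$;
\item each $Z_r$ is a set of fewer than $t$ pairs.
\end{itemize}
The context \emph{fits} $y$ if $y$ belongs to all its classes. The prefixes of a
context that fits $y$ also fit $y$. There are at most
$(|V|n^{2t}+1)^h\le N_0$ choices for the address and the sets $Z_r$. Given these,
the classes are determined by the last class, or by any $y$ that the context fits.
Hence
\begin{equation}
\label{eq:count}
\text{at most $N_0$ contexts fit a given $y$, and there are at most $N$ contexts
in all.}
\end{equation}

\paragraph{Exposures and pins.}
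Let $\mu_i$ be the distribution of $X_i(x)$ for $x\sim\mu$. A \emph{forecast} $q$
assigns to every nonempty context $\sigma$ and every $i\in V$ a nonnegative
function $q_{\sigma,i}$ on $X_i(\cX)$ of total mass at most one. We always set
$q_{\emptyset,i}=\mu_i$. For now $q$ is arbitrary, and we choose it in
Lemma~\ref{lem:fixed}. Define the \emph{exposures}
\[
\lambda_i(\sigma,x)=\max_{\sigma'\text{ a prefix of }\sigma}
\log\frac{q_{\sigma',i}(X_i(x))}{\mu_i(X_i(x))},
\qquad
\Lambda_i(y,x)=\max_{\sigma'\text{ fits }y}
\log\frac{q_{\sigma',i}(X_i(x))}{\mu_i(X_i(x))}.
\]
Here $\log0=-\infty$, and the prefixes of $\sigma$ include $\emptyset$ and
$\sigma$. Both exposures depend on $x$ only through $X_i(x)$, and
\begin{equation}
\label{eq:mono}
\lambda_i(\sigma,x)\le\Lambda_i(y,x)\qquad\text{whenever $\sigma$ fits $y$.}
\end{equation}

Choose thresholds $\theta_i=D-\delta_i$ for $i\in V$, where the $\delta_i$ are
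independent and $\Prob[\delta_i>z]=2^{-z/W}$ for $z\ge0$. The set of \emph{pinned}
nodes is
\[
P(\sigma,x)=\{i\in V\colon\lambda_i(\sigma,x)>\theta_i\},
\]
and the \emph{pattern} of $x$ at $\sigma$ is $\{(i,X_i(x))\colon i\in P(\sigma,x)\}$.

Next we define the set $H_\sigma$ of inputs allowed in a context. Put
$H_\emptyset=\cX$. If the last frame of $\sigma$ is $(\ell,v,\Gamma,Z)$, then
$H_\sigma$ consists of all $x\in H_{\sigma^-}$ such that:
\begin{enumerate}
\item[(H1)] $(x,y)\in T'_v$ for $y\in\Gamma$ (the choice of $y\in\Gamma$ is
irrelevant);
\item[(H2)] $A(x)\cap\spn{F_\Gamma\cup Z}=\emptyset$;
\item[(H3)] $\lambda_i(\sigma,x)\le\theta_i+W$ for all $i\in V$, and
$\lambda_i(\sigma,x)\le\theta_i+\ell\Delta$ for all $i\notin P(\sigma^-,x)$.
\end{enumerate}
Partition $H_\sigma$ according to the pattern at $\sigma$, and call the resulting
sets the \emph{parts} of $\sigma$. Every part of $\sigma$ lies in a part of
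$\sigma^-$. Indeed, $P(\sigma^-,x)\subseteq P(\sigma,x)$, and $X_i(x)$ determines
whether $i\in P(\sigma^-,x)$. If all thresholds are nonnegative, then nothing is
pinned at the empty context, and its only part is $\cX$.

\paragraph{Discarding inputs.}
Given $q$ and $\theta$, we construct a set $\cX_\theta\subseteq\cX$. First discard
every $x$ for which some nonempty $\sigma$ has $x\in H_\sigma$ and
$|P(\sigma,x)|>K$. Then apply the following rules for as long as possible, where
$\cX'$ is the current set and $\sigma$ is any nonempty context.
\begin{enumerate}
\item[(R1)] If $Q$ is a part of $\sigma^-$ and
$0<\mu(\cX'\cap Q\cap H_\sigma)<2^{-K}\mu(Q)$, discard $\cX'\cap Q\cap H_\sigma$.
\item[(R2)] If $Q$ is a part of $\sigma$ and $0<\mu(\cX'\cap Q)<2^{-b}$, discard
$\cX'\cap Q$.
\end{enumerate}
We choose among the applicable steps by an order on rules, contexts and subsets of
$\cX$ that is fixed in advance. Let $\cX_\theta$ be the final set. Call $\theta$
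\emph{regular} if all $\theta_i\ge0$ and $\mu(\cX_\theta)\ge1/2$.

\begin{lemma}
\label{lem:regular}
For every forecast, $\theta$ is regular with probability at least $1-5\cdot2^{-h}$.
\end{lemma}

\begin{proof}
Some threshold is negative with probability at most $|V|2^{-D/W}\le2^{-h}$.

Fix $x$ and a nonempty $\sigma$. The numbers $\lambda_i=\lambda_i(\sigma,x)$ do not
depend on $\theta$. Define independent random variables
\[
\xi_i=\begin{cases}
1&\text{if }\lambda_i\le\theta_i,\\
2&\text{if }\theta_i<\lambda_i\le\theta_i+W,\\
0&\text{if }\lambda_i>\theta_i+W.
\end{cases}
\]
For every real $z$ we have $\Prob[\delta_i>z]\le2\,\Prob[\delta_i>z+W]$. Taking
$z=D-\lambda_i$ gives $\Prob[\xi_i=2]\le\Prob[\xi_i=0]$, and so $\EX\,\xi_i\le1$. If
$x\in H_\sigma$ and $|P(\sigma,x)|>K$, then (H3) implies $\prod_i\xi_i>2^K$. By
Markov's inequality, this has probability at most $2^{-K}$. The measure discarded
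in the first stage therefore has expectation at most $N2^{-K}=2^{-h}$, and it
exceeds $1/4$ with probability at most $4\cdot2^{-h}$.

Each rule is applied at most once for each $\sigma$ and $Q$. The parts of $\sigma^-$
are disjoint, so (R1) discards measure at most $N2^{-K}=2^{-h}$ in total. A part
that meets $\cX'$ has a pattern with at most $K$ entries, and there are at most
$(|V|2^{s'}+1)^K\le2^{b-K}$ such patterns. Hence (R2) also discards measure at most
$N2^{-K}=2^{-h}$. The lemma follows because $1/4+2\cdot2^{-h}\le1/2$.
\end{proof}

\paragraph{Alice's experiment.}
We now describe a random experiment that does not involve Bob's input. Draw
$\theta$. If it is not regular, nothing further is defined. Otherwise, set
$C_\emptyset=\cX_\theta$ and draw $x_\emptyset\sim\mu(\cdot\mid C_\emptyset)$. Then
process the nonempty contexts in order of length. If $C_{\sigma^-}$ is defined and
\[
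G_\sigma=C_{\sigma^-}\cap H_\sigma
\]
is nonempty, draw $x_\sigma\sim\mu(\cdot\mid G_\sigma)$ with fresh randomness, and
let $C_\sigma$ be the intersection of $\cX_\theta$ with the part of $\sigma$ that
contains $x_\sigma$. In all other cases, $x_\sigma$ and $C_\sigma$ are undefined. Any
event that mentions $x_\sigma$ includes the condition that it is defined.

We call $C_\sigma$ the \emph{cell} of $\sigma$. Since parts are nested, the possible
values of $C_\sigma$ partition $G_\sigma$. In particular,
$C_\sigma\subseteq C_{\sigma^-}$. All inputs in $C_\sigma$ have the same pinned set,
which we denote by $P_\sigma$, and $X_i$ is constant on $C_\sigma$ for each
$i\in P_\sigma$. Note that $P_\emptyset=\emptyset$.

\begin{lemma}
\label{lem:cells}
For every forecast and every context $\sigma$, the following hold.
\begin{enumerate}
\item Given $C_\sigma$, the distribution of $x_\sigma$ is $\mu(\cdot\mid C_\sigma)$.
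\item At most $M$ pairs are heavy for $C_\sigma$, and no pair is heavy for
$C_\emptyset$.
\item For every $x$, we have $\Prob[x_\emptyset=x]\le2\mu(x)$ and
$\Prob[x_\sigma=x]\le2^{hK+1}\mu(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 holds because the possible cells partition $G_\sigma$. For nonempty $\sigma$,
rule (R2) guarantees $\mu(C_\sigma)\ge2^{-b}$, so Lemma~\ref{lem:heavy} applies. In
$C_\emptyset$, each pair occurs with probability at most $2/c<\gamma$. This proves
item 2.

The first bound in item 3 follows from regularity. For nonempty $\sigma$, rule (R1)
guarantees $\mu(G_\sigma)\ge2^{-K}\mu(C_{\sigma^-})$ whenever
$G_\sigma\ne\emptyset$. Counting undefined terms as zero and using item 1, we get
\[
\Prob[x_\sigma=x]=\EX\bigl[\mu(x\mid G_\sigma)\bigr]
\le2^K\,\EX\bigl[\mu(x\mid C_{\sigma^-})\bigr]=2^K\,\Prob[x_{\sigma^-}=x].
\]
A context has at most $h$ frames, so the second bound follows.
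\end{proof}

We next choose a forecast that correctly predicts the experiment it defines.

\begin{lemma}
\label{lem:fixed}
There is a forecast $q$ such that, for every context $\sigma$, every node $i$ and
every $a\in X_i(\cX)$,
\begin{equation}
\label{eq:fixed}
\Prob[X_i(x_\sigma)=a]\le2q_{\sigma,i}(a)
\qquad\text{and}\qquad
\Prob[X_i(x_\sigma)=a]\le2^{D+W}\mu_i(a).
\end{equation}
The probabilities include the choice of $\theta$.
\end{lemma}

\begin{proof}
The forecasts form a nonempty compact convex set in a Euclidean space. Define a map
$\Phi$ from this set to itself by
\[
\Phi(q)_{\sigma,i}(a)=\Prob[X_i(x_\sigma)=a]\qquad(\sigma\ne\emptyset),
\]
where the experiment is run with $q$. For fixed $\theta$, the experiment depends on
$q$ only through the truth values of the finitely many inequalities
\[
q_{\sigma,i}(a)\le2^{\theta_i+j\Delta}\mu_i(a),\qquad j\in\{0,\dots,h+1\}.
\]
Fix $q$. Each $\theta_i$ has a continuous distribution and each $\mu_i(a)$ is
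positive, so for almost every $\theta$ none of these holds with equality. For such
$\theta$, the conditional distribution of the experiment is the same for all
forecasts close enough to $q$. By dominated convergence, $\Phi$ is continuous at $q$.

Brouwer's theorem gives a forecast with $\Phi(q)=q$. Let $\sigma$ be nonempty. The
first inequality in \eqref{eq:fixed} is then immediate. If
$\Prob[X_i(x_\sigma)=a]>0$, then for some $\theta$ there is an $x\in H_\sigma$ with
$X_i(x)=a$. By (H3) and $\theta_i\le D$,
\[
\Prob[X_i(x_\sigma)=a]=q_{\sigma,i}(a)\le2^{\theta_i+W}\mu_i(a)\le2^{D+W}\mu_i(a).
\]
For the empty context, both inequalities follow from
$\Prob[x_\emptyset=x]\le2\mu(x)$.
\end{proof}

Fix this forecast from now on, and let $y\sim\nu$ be independent of the experiment.
Call $x$ \emph{exceptional} for $(\sigma,y)$ if at least one of the following holds:
\begin{enumerate}
\item[(E1)] $\Lambda_i(y,x)>\lambda_i(\sigma,x)+\Delta$ for some $i\in V$;
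\item[(E2)] $(x,y)\in E_i$ for some $i\in V$;
\item[(E3)] $(x,y)\in E_*$.
\end{enumerate}

\begin{lemma}
\label{lem:exceptional}
With probability at least $1-2^{-h}$, the following holds. For every context $\sigma$
that fits $y$ and has a defined cell, the inputs that are exceptional for
$(\sigma,y)$ make up at most half of the measure of $C_\sigma$.
\end{lemma}

\begin{proof}
We bound the expected number of contexts $\sigma$ that fit $y$ and have an
exceptional $x_\sigma$.

For (E1), fix $y$, $\sigma$ and $i$. If (E1) holds at $i$ and $a=X_i(x_\sigma)$, then
$q_{\sigma,i}(a)<2^{-\Delta}q_{\sigma',i}(a)$ for some $\sigma'$ that fits $y$. By
\eqref{eq:count} and \eqref{eq:fixed}, this has probability at most
\[
2\sum_{\sigma'\text{ fits }y}\ \sum_a2^{-\Delta}q_{\sigma',i}(a)\le2N_02^{-\Delta}.
\]
Summing over $i$ and over the contexts $\sigma$ that fit $y$ gives at most
$2^{h+1}N_0^22^{-\Delta}=2^{h+1-h^4}$.

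For (E2), fix $y$, $\sigma$ and $i$ again. Membership of $(x,y)$ in $E_i$ depends on
$x$ only through $X_i(x)$. Thus \eqref{eq:fixed} gives
\[
\Prob[(x_\sigma,y)\in E_i]\le2^{D+W}\mu\{x\colon(x,y)\in E_i\}.
\]
Sum over $i$ and over the contexts that fit $y$, and then average over $y$. By
\eqref{eq:errors}, the result is at most $N_02^{D+W}2^{h+1-m}=2^{h+1-h^4}$.

For (E3), item 3 of Lemma~\ref{lem:cells} and \eqref{eq:errors} give, in the same way,
the bound $N_02^{hK+1}2^{h-m'}=2^{h+1-h^4}$.

By item 1 of Lemma~\ref{lem:cells}, if more than half of $C_\sigma$ is exceptional,
then $x_\sigma$ is exceptional with conditional probability more than one half. So the
lemma's conclusion fails with probability at most $6\cdot2^{h+1-h^4}\le2^{-h}$.
\end{proof}

\paragraph{Avoiding Bob's pairs.}
Fix an outcome of the experiment with $\theta$ regular. Given an address $\tau$ and an
input $y$ in a class of $\tau$, the following deterministic procedure tries to find a
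context whose cell has no heavy pair in $B(y)$. We call its result the \emph{settled}
context of $\tau$.

The empty context is settled for the empty address. Suppose that $\tau$ ends with
$(\ell,v)$, and let $\Gamma\in\cP_\tau$ contain $y$. First run the procedure for
$\tau^-$, and stop if it has no result. Otherwise, let $\sigma$ be its result, set
$Z=\emptyset$, and make up to $t$ trials of the following form.
\begin{enumerate}
\item Let $\sigma'$ be $\sigma$ followed by the frame $(\ell,v,\Gamma,Z)$. If
$C_{\sigma'}$ is undefined, stop. In this case $\tau$ \emph{stalls}.
\item Test the heavy pairs of $C_{\sigma'}$ for membership in $B(y)$, in a fixed
order. If none belongs to $B(y)$, return $\sigma'$. Otherwise, add the first one that
does to $Z$.
\end{enumerate}
If all $t$ trials add a pair, then $\tau$ \emph{overflows}. Throughout the trials we
have $Z\subseteq B(y)$. Every settled context fits $y$ and has a defined cell with no
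heavy pair in $B(y)$. For the empty context, this follows from
Lemma~\ref{lem:cells}.

\begin{lemma}
\label{lem:overflow}
For every outcome of the experiment with $\theta$ regular, the probability over
$y\sim\nu$ that some address overflows is at most $2^{-h^2}$.
\end{lemma}

\begin{proof}
Fix a nonempty address $\tau$ and condition on $y\in\Gamma$, where
$\Gamma\in\cP_\tau$. This fixes the class of $y$ at every prefix of $\tau$. The
procedure, including its recursive calls, is then a decision tree that makes at most
$htM$ queries of the form ``is $u\in B(y)$?''

Call a query a \emph{surprise} if its answer is yes and its pair is outside
$\spn{F_\Gamma\cup S}$, where $S$ is the set of pairs of the earlier surprises. Since
$\spn{F_\Gamma\cup S}\subseteq B(y)$, a query that is not a surprise is answered yes
exactly when its pair is in $\spn{F_\Gamma\cup S}$. Consequently, the positions of the
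first $t$ surprises determine the whole run up to the last of them. In particular,
they determine the set $F$ of these $t$ pairs. This set is disjoint from $F_\Gamma$,
and $F\cup F_\Gamma$ is a forest. By item 2 of Lemma~\ref{lem:classes} and
\eqref{eq:c}, the probability of at least $t$ surprises is at most
\[
(htM)^tc^{-t/2}\le8^{-t}=2^{-3h^2}.
\]

Now suppose that $\tau$ overflows. Each pair added to $Z$ in a trial for $\tau$ belongs
to $A(x)$ for some $x\in C_{\sigma'}$. By (H2), it is outside $\spn{F_\Gamma\cup Z}$ at
that time. So the final set $F_\Gamma\cup Z$ is a forest with $|F_\Gamma|+t$ edges. It
lies in $\spn{F_\Gamma\cup S}$, where $S$ now contains the pairs of all surprises.
Hence $|S|\ge t$. A union bound over the at most $2^{2h^2}$ addresses completes the
proof.
\end{proof}

It remains to carry out the walk.

\begin{proof}
(\textbf{Theorem~\ref{thm:main}}).
The failure probabilities in Lemmas~\ref{lem:classes}, \ref{lem:regular},
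\ref{lem:exceptional} and~\ref{lem:overflow} sum to less than one. We may therefore
fix $y$ and an outcome of the experiment such that $y$ lies in a class of every
address, $\theta$ is regular, the conclusion of Lemma~\ref{lem:exceptional} holds, and
no address overflows. The rest of the argument is deterministic.

We first bound the exposures of pinned nodes.

\begin{prop}
\label{prop:pins}
Let $\sigma$ fit $y$ and have a defined cell, and let $x\in C_\sigma$.
\begin{enumerate}
\item If $\sigma$ has last scale $\ell$ and $i\in P_\sigma\setminus P_{\sigma^-}$, then
$\Lambda_i(y,x)\le\theta_i+(\ell+1)\Delta$.
\item For every $i\in P_\sigma$, we have $\Lambda_i(y,x)\le\theta_i+W$.
\end{enumerate}
\end{prop}

\begin{subproof}
For item 1, choose $x'\in C_\sigma$ that is not exceptional for $(\sigma,y)$. Since $i$
is pinned, $X_i(x)=X_i(x')$. The failure of (E1), together with (H3), gives
\[
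\Lambda_i(y,x)=\Lambda_i(y,x')\le\lambda_i(\sigma,x')+\Delta
\le\theta_i+(\ell+1)\Delta.
\]
For item 2, apply item 1 to the shortest prefix of $\sigma$ at which $i$ is pinned.
This prefix is nonempty and fits $y$, its cell contains $x$, and its last scale is at
most $h$.
\end{subproof}

Call $R\subseteq\cX$ \emph{robust} if, for every $J\subseteq B(y)$ with $|J|\le k$, some
$x\in R$ has $A(x)\cap J=\emptyset$. The \emph{node} of a context is the node in its
last frame, or the root if the context is empty.

\begin{prop}
\label{prop:walk}
Let $0\le\ell\le h$. Let $\sigma$ be a settled context with node $v$, all of whose scales
exceed $\ell$. Then there are a directed path with $2^\ell$ edges from $v$ to some node
$v'$, and a robust set $R\subseteq C_\sigma$, such that every $x\in R$ satisfies
\begin{equation}
\label{eq:walk}
(x,y)\in T'_{v'}\qquad\text{and}\qquad
\Lambda_i(y,x)\le\theta_i+(\ell+1)\Delta\quad\text{for all }i\notin P_\sigma.
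\end{equation}
\end{prop}

\begin{subproof}
We use induction on $\ell$.

Let $\ell=0$, and let $R_0$ be the set of inputs in $C_\sigma$ that are not exceptional
for $(\sigma,y)$. Then $\mu(R_0\mid C_\sigma)\ge1/2$. For $x\in R_0$, the sets $T_i$ and
$T'_i$ agree at $(x,y)$ for every node $i$. Hence $(x,y)\in T_v$, by (H1) or because $v$
is the root.

If $v$ were a sink, its label would belong to $A(x)\cap B(y)$ for all $x\in R_0$. It
would then be a heavy pair of $C_\sigma$ in $B(y)$, which is impossible because $\sigma$
is settled. So $v$ is not a sink. Since the degree is at most $h$, there is a child $v'$
for which
\[
R=\{x\in R_0\colon(x,y)\in T_{v'}\}
\]
satisfies $\mu(R\mid C_\sigma)\ge1/(2h)$. No pair of $B(y)$ is heavy for $C_\sigma$.
Thus, for any $J\subseteq B(y)$ with $|J|\le k$, the inputs whose graphs meet $J$ have
relative measure less than $k\gamma=1/(2h)$ in $C_\sigma$. So $R$ is robust. For
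$x\in R$ we have $(x,y)\in T'_{v'}$, and for $i\notin P_\sigma$ we have
$\Lambda_i(y,x)\le\lambda_i(\sigma,x)+\Delta\le\theta_i+\Delta$. This proves the base
case.

Now let $\ell\ge1$. For the first half of the walk, apply the induction hypothesis to
$\sigma$. We get a path with $2^{\ell-1}$ edges from $v$ to a node $v_1$, and a robust
set $R_1\subseteq C_\sigma$ whose members satisfy
\begin{equation}
\label{eq:half}
(x,y)\in T'_{v_1}\qquad\text{and}\qquad
\Lambda_i(y,x)\le\theta_i+\ell\Delta\quad\text{for all }i\notin P_\sigma.
\end{equation}
Let $\tau$ be the address of $\sigma$ followed by $(\ell,v_1)$, and let
$\Gamma\in\cP_\tau$ contain $y$.

We claim that $\tau$ does not stall. Consider a trial with context $\sigma'$ and last
frame $(\ell,v_1,\Gamma,Z)$. The set $J=\spn{F_\Gamma\cup Z}$ lies in $B(y)$, and
$|J|\le k$ by item 3 of Lemma~\ref{lem:classes}. By robustness, some $x\in R_1$ has
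$A(x)\cap J=\emptyset$. This input satisfies (H2) for $\sigma'$, and it satisfies (H1) by
\eqref{eq:half}. For (H3), note that $\sigma'$ fits $y$, so
$\lambda_i(\sigma',x)\le\Lambda_i(y,x)$ by \eqref{eq:mono}. If $i\notin P_\sigma$, this
is at most $\theta_i+\ell\Delta\le\theta_i+W$ by \eqref{eq:half}. If $i\in P_\sigma$, it
is at most $\theta_i+W$ by item 2 of Proposition~\ref{prop:pins}. Therefore
$x\in C_\sigma\cap H_{\sigma'}$, and $C_{\sigma'}$ is defined. This proves the claim.

Since $\tau$ neither stalls nor overflows, it has a settled context $\sigma_1$. This
context has node $v_1$ and last scale $\ell$, and $\sigma_1^-=\sigma$. For the second
half of the walk, apply the induction hypothesis to $\sigma_1$. We get a path with
$2^{\ell-1}$ edges from $v_1$ to a node $v'$, and a robust set
$R\subseteq C_{\sigma_1}\subseteq C_\sigma$ with $(x,y)\in T'_{v'}$ for all $x\in R$.

Let $x\in R$ and $i\notin P_\sigma$. If $i\notin P_{\sigma_1}$, the induction hypothesis
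gives $\Lambda_i(y,x)\le\theta_i+\ell\Delta$. If $i\in P_{\sigma_1}$, item 1 of
Proposition~\ref{prop:pins} gives $\Lambda_i(y,x)\le\theta_i+(\ell+1)\Delta$. Thus
\eqref{eq:walk} holds, and joining the two paths completes the induction.
\end{subproof}

Apply Proposition~\ref{prop:walk} to the empty context with $\ell=h$. It gives a directed
path with $2^h$ edges. The graph is acyclic, so this path has $2^h+1$ distinct nodes,
contradicting $|V|\le2^h$.
\end{proof}

\section{Proofs of Section \ref{sec:real} (Real Communication)}
\label{app:real}

We first give the simulation, following \cite{Fol22}.

\begin{proof}
(\textbf{Lemma~\ref{lem:sim}}).
Consider one comparison of $f(x)$ with $g(y)$. Replacing values by their ranks, we may
assume that both functions output $p$-bit integers, most significant bit first. For
$0\le j\le p$, let $S_j$ be the set of inputs on which the first $j$ bits agree. For
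$j<p$, the set $S_j$ splits into three sets: $S_{j+1}$, the subset where the next bits
are $(0,1)$, and the subset where they are $(1,0)$. Each is an intersection of an
equality set with a rectangle, and hence is an equality set. This gives a tree with $p$
inner nodes and $2p+1$ leaves, and the result of the comparison is constant at each leaf.

Substitute such trees for the queries of a comparison tree of depth $d$, intersecting the
sets along each path. We call the result its \emph{expansion}. By induction on $d$, it has
at most $(3p+1)^d$ nodes. All its sets are equality sets, and each inner set is
partitioned by its three children.

Call the accepting leaves of the expanded membership tree of $v$ the \emph{pieces} of $v$.
They partition $T_v$. For the root, use the membership tree of depth zero, so that its only
piece is $\cX\times\cY$. The new protocol has a node $(v,S)$ with set $S$ for every piece
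$S$ of every node $v$. If $v$ is a sink, then $(v,S)$ is a sink with the same label.

If $v$ is not a sink, consider the comparison tree of depth at most $2w$ that first computes
a child $v'$ and then runs the membership tree of $v'$. Take a copy of its expansion,
intersect all its sets with $S$, and identify its root with $(v,S)$. Since
$S\subseteq T_v$, each nonempty leaf lies in a piece $S'$ of the corresponding child $v'$.
Give that leaf the single child $(v',S')$. Make each empty leaf a sink with an arbitrary
label.

The result is acyclic and is a protocol with equality of degree at most three. Each original
node contributes at most $(3p+1)^w(3p+1)^{2w}$ nodes.
\end{proof}

\begin{proof}
(\textbf{Theorem~\ref{thm:real}}).
In both problems $|\cX|,|\cY|\le c^{c^2+c}$, so we may take $p=c^3$ for large $c$. Consider
a protocol of size $L$ and real cost at most $c^{1/160}$. Lemma~\ref{lem:sim} and
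Theorem~\ref{thm:eq} give
\[
\log L>\lfloor c^{1/150}\rfloor-3c^{1/160}\log(3c^3+1).
\]
For sufficiently large $c$, the right side is at least $c^{1/160}$.
\end{proof}

\section{Proofs of Section \ref{sec:proofs} (Refutations)}
\label{app:proofs}

We use the standard conversion of a refutation into a protocol \cite{Kra97,GGKS20}.

\begin{proof}
(\textbf{Theorem~\ref{thm:proofs}}).
We associate a truth assignment with each input $(x,y)$, so that every variable is set by
one player. For the bit pigeonhole formula, $x_i$ gives the first half of the address of
pigeon $i$, and $y_i$ gives the second half. If a clause for pigeons $i$ and $j$ is
falsified, then $\{i,j\}$ is a valid answer to \Coll{}.

For the clique--coloring formula, Alice sets $e$ to be the complete graph on $x$ and lets
$\kappa$ list its vertices in increasing order. Bob sets $\chi$ according to $y$. Only a
clause $\neg e_{ij}\lor\neg\chi_{i,d}\lor\neg\chi_{j,d}$ can be falsified, and in that case
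$\{i,j\}$ is a valid answer to \CC{}.

Given a refutation, create a node for every line, whose set consists of the inputs that
falsify it. The last line is the root, and the children of a derived line are its premises.
A clause is a sink labeled by the answer just described. A line that is never falsified is a
sink with an arbitrary label. By soundness, this is a protocol of degree at most two, and
its size is the length of the refutation.

Moving Bob's terms to the right turns a linear test into $f(x)\ge g(y)$ or $f(x)=g(y)$. In
the second case, we encode the finitely many group elements that occur by distinct real
numbers. Each test is then a single comparison. So the protocol has real cost at most $w$,
and Theorem~\ref{thm:real} applies.
\end{proof}

\end{document}
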